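\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\fB}{\mathfrak B}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbb A}\newcommand{\bB}{\mathbb B}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\holim}{holim}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
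\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Analytic Torsion and Diffeomorphism Groups in All Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a closed aspherical manifold of odd dimension $n$. Under a hypothesis
on $\Gamma=\pi_1(Z)$, Lott's noncommutative analytic torsion maps
$\pi_i(\Diff(Z))\otimes\C$ to $\bigoplus_{j\ge1}H_{i+1-4j}(\Gamma;\C)$. He expected
this map to be nontrivial for small $i$. We show that for $n\ge7$ it is onto for
every $i$. We also show that $\pi_{4j-1}(\Diff_\partial(D^n))$ has an element of
infinite order, detected by analytic torsion, for every odd $n\ge5$ and every $j\ge1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $Z$ be a closed connected aspherical smooth manifold of odd dimension $n$,
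with fundamental group $\Gamma$. Farrell and Hsiang \cite{FH} predicted that when
$i>1$ is small relative to $n$,
\begin{equation}\label{FH}
\pi_i(\Diff(Z))\otimes\Q\;\cong\;\bigoplus_{j\ge1}H_{i+1-4j}(\Gamma;\Q).
\end{equation}
This is a theorem for many groups \cite{FJ}.

Lott \cite{L} gave an analytic candidate for the map in (\ref{FH}). It uses an
involutive Fr\'echet locally $m$-convex algebra $\fB$, with
$\C\Gamma\subset\fB\subset C^*_r\Gamma$, which is closed under the holomorphic
functional calculus. Call a group cocycle $\tau\in Z^q(\Gamma;\C)$
\emph{extendable} if the associated cyclic cocycle $Z_\tau$ extends continuously to
$\fB$. An element $\alpha\in\pi_i(\Diff(Z))$ determines a fiber bundle over
$S^{i+1}$. By integrating a relative torsion form of this bundle and pairing with
$Z_\tau$, Lott obtained an invariant $\langle\tau,\cT(\alpha)\rangle\in\C$. He worked
under the following assumption, which holds for virtually nilpotent groups and for
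hyperbolic groups.

\begin{hypothesis}\label{hyp}
The algebra $\fB$ can be chosen so that every class in $H^*(\Gamma;\C)$ has an
extendable representative.
\end{hypothesis}

Fix extendable representatives for a basis of $H^*(\Gamma;\C)$. The pairings then
form a linear map
\begin{equation}\label{Tmap}
\cT:\pi_i(\Diff(Z))\otimes\C\longrightarrow\bigoplus_{j\ge1}H_{i+1-4j}(\Gamma;\C).
\end{equation}
Lott expected the components of (\ref{Tmap}) to be nonzero, at least in the range of
(\ref{FH}), and left this open. We prove that the map is onto, with no
restriction on the degree.

\begin{theorem}\label{thm1}
Let $Z$ be a closed connected aspherical manifold of odd dimension $n\ge5$ whose
fundamental group satisfies Hypothesis \ref{hyp}. If $n=5$, assume that
$p_1(TZ)=0$ in rational cohomology. Then (\ref{Tmap}) is onto for every $i>1$.
\end{theorem}

In particular, the right side of (\ref{FH}) is a lower bound for the left side in
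all degrees. The statement is false for $n=3$, since the higher homotopy groups of
$\Diff(T^3)$ vanish \cite{H}.

Theorem \ref{thm1} follows from a result about arbitrary closed manifolds and
individual cocycles. Let $\pi_i^0(Z)$ be the kernel of the map from
$\pi_i(\Diff(Z))$ to $\pi_i$ of the space of self-homotopy equivalences of $Z$.
For aspherical $Z$ and $i>1$, it is the whole group. We will see that
$\langle\tau,\cT(\cdot)\rangle$ is a homomorphism on $\pi_i^0(Z)$ whenever $\tau$ is
extendable of degree at most $i-2$.

\begin{theorem}\label{thm2}
Let $Z$ be a closed connected manifold of odd dimension $n\ge5$. Take
$x\in H_q(Z;\Q)$ and $j\ge1$, and put $i=q+4j-1$. If $n=5$ and $q>3$, assume that
$p_1(TZ)=0$ rationally. Then there are $\alpha\in\pi_i^0(Z)$ and a constant
$c\ne0$ such that for each extendable cocycle $\tau$ of $\pi_1(Z)$,
\[
\langle\tau,\cT(\alpha)\rangle=
\begin{cases}
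c\,\langle\tau,x\rangle&\text{if }\deg\tau=q,\\
0&\text{if }q<\deg\tau\le i-2.
\end{cases}
\]
\end{theorem}

The case $q=0$ already gives new information about discs.

\begin{theorem}\label{thm3}
For every odd $n\ge5$ and every $j\ge1$, there is an element of
$\pi_{4j-1}(\Diff_\partial(D^n))$ whose image in $\pi_{4j-1}(\Diff(Z))$ has nonzero
torsion invariant, and hence infinite order, for every closed connected $n$-manifold $Z$.
\end{theorem}

For small $j$ these are the classes which Farrell and Hsiang obtained from
$K_{4j+1}(\Z)$. Krannich \cite{Kr} and Krannich--Randal-Williams \cite{KR} extended
the computation of $\pi_*(\Diff_\partial(D^n))\otimes\Q$ to degrees up to about $n$
and $3n/2$, respectively. For solid tori, degrees up to about $n$ are reached in
\cite{LM}. To our knowledge, in any fixed dimension the $K$-theory classes were
known to exist for only finitely many $j$. A result in all degrees for a different
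family, the Pontryagin--Weiss classes, is due to Krannich and Kupers \cite{KK2}.

Two restrictions remain. We keep Hypothesis \ref{hyp}, which enters the definition of
(\ref{Tmap}). We also do not settle the case where $n=5$, $p_1(TZ)\ne0$ and $q\in\{4,5\}$.

The paper is arranged as follows. In Section \ref{sec2} we rewrite the relative
torsion form, using coordinates in which the large-time decay is exponential. No
closed range assumption is made on the individual complexes. We show that the
components of high degree are rigid under deformations of the flat structure. For
$\fB=\C$, rigidity goes back to Bismut and Goette \cite{BG}.

In Section \ref{sec3} we deduce a cut-and-paste formula from rigidity. The rotation
used there is familiar from relative index theory \cite{Bu} and from gluing formulas
for torsion \cite{Le}. For $\fB=\C$, additivity of the Bismut--Lott torsion is due to
Puchol, Zhang and Zhu \cite{PZZ}.

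Section \ref{sec4} contains the step which removes the stable range. We show that
if $\SL_g(\Z)$ acts up to homotopy on a diagram of spaces, then its rational
cohomology survives in the classifying space of the automorphisms of the diagram.
The underlying algebraicity is in the spirit of Sullivan \cite{Su}, To\"en \cite{To}
and Kupers--Randal-Williams \cite{KuR}. For a single space, a splitting of this kind
was proved by Berglund and Zeman \cite{BZ}.

In Section \ref{sec5} we apply this to embedding calculus, and so construct
$D^5$-bundles over $S^{4j}$ with nonzero torsion. The passage from self-embeddings to
discs is Weiss's method \cite{W,Ku}. Its interaction with the Borel classes in a
range of degrees appears in \cite{Kr,KR}, and Ebert \cite{E} showed that stable disc
bundles become homologically trivial in connected sums of products of spheres.

In Section \ref{sec6} we insert the disc bundles along cycles of $Z$, as Goette and
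Igusa \cite{GI} did with Hatcher's bundles in the stable range, and prove the theorems.

\section{Superconnections and Relative Torsion}\label{sec2}

We use the language of \cite[Sections 2, 4, 5]{L}. Put $\Lambda=C^*_r\Gamma$. Fix an
extendable cocycle of degree $q$, and let $\varphi$ be the corresponding closed graded
trace on the noncommutative forms $\Omega_q(\fB)$. The trivial group is allowed, in
which case $\fB=\C$ and $q=0$. Let $B$ be a compact manifold, possibly with boundary.
We write $\eta^{[p]}$ for the degree-$p$ part of a form on $B$, and $\equiv$ for
equality modulo exact forms.

\subsection{Complexes and Comparison Maps}

A \emph{complex} over $B$ will be a $\Z$-graded bundle $\cW$ of $\fB$-modules with a
Hermitian metric, a flat $\fB$-linear superconnection $a=\sum_k a_k$, and a
grading-preserving connection $\partial$ in the noncommutative direction. Here $a_k$
raises the form degree by $k$ and the grading by $1-k$. We only consider finite direct
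sums of complexes of two types.

\emph{Geometric type.} Let $M\to B$ be a bundle with closed odd-dimensional fibers, and
$\cE$ a flat $\fB$-vector bundle on $M$. Choose a vertical metric, a horizontal
distribution, a Hermitian metric on $\cE$ and a connection $\partial$ on $\cE$. Then
$\cW$ is the bundle of fiberwise $\cE$-valued forms, and $a=d^M$
\cite[Section 6.2]{L}.

We also allow the following twist. Let $M_0\to B$ have closed fibers. Suppose that $M$
contains two disjoint copies of the neck $[-1,1]\times M_0$, in codimension zero and over
$B$, on which all the data agree. Regard forms on the two necks as $\C^2$-valued forms
on one neck. Let $\chi:[-1,1]\to[0,1]$ be $0$ near $-1$ and $1$ near $1$. For
$\theta\in\R$, put
\begin{equation}\label{twist}
a=d^M+\theta\,d\chi\wedge J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
This is flat. The new term is a bundle endomorphism supported inside the neck, so the
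local constructions of parametrices and heat kernels are unaffected.

\emph{Finite type.} Here $\fB=\C$, the bundle $\cW=H$ has finite rank, and $a_0=0$.
Thus $a_1=\nabla$ is a flat connection.

\begin{definition}
A comparison map $K:\cW'\to\cW$ is an $\Omega(B)$-linear and $\fB$-linear map
$K=\sum_kK_k$, of total degree zero, with $aK=Ka'$. We require the $K_k$ to be smooth
families of smoothing operators. We also require that on each fiber, after extending
scalars to $\Lambda$, the map $K_0$ is a chain homotopy equivalence whose inverse and
homotopies are continuous on smooth sections.
\end{definition}

For any complex put $S=\exp(-[a,a_0^*])$, where brackets are graded. The exponent is
minus the fiberwise Laplacian plus nilpotent terms, and it commutes with $a$. So
$S:\cW\to\cW$ is a comparison map, with $S_0$ homotopic to the identity. If
$f:M\to M'$ is a smooth fiber homotopy equivalence and $\cE=f^*\cE'$, then
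$f^*S':\cW'\to\cW$ is a comparison map.

\subsection{The Torsion Form}

Given $K$ and $r\in\R$, let $c=\sum_kc_k$ be the flat superconnection on the mapping
cone $\cW\oplus\cW'[1]$ of $rK$. Let $N$ be the number operator. Fix a smooth function
$\rho:(0,\infty)\to[0,1]$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. On
$[0,1]_u\times(0,\infty)_s\times B$ consider
\begin{equation}\label{A}
\bA=du\,\partial_u+ds\,\partial_s+\omega N+\partial+
\sum_{k\ge0}s^{(1-k)/2}\left(u^kc_k+(1-u)^kc_k^*\right),\quad r=\rho(s).
\end{equation}
We take $\omega=0$, except that when there is no summand of finite type we also allow
$\omega=\omega_1(u)\,du+\omega_2(u)\,ds/s$. Put
$\ch(\bA)=\varphi\,\TR_s(e^{-\bA^2})$. This is an ordinary closed differential form.
If the data depend smoothly on a further parameter $\theta\in[0,1]$, we add
$d\theta\,\partial_\theta$ to $\bA$.

\begin{lemma}\label{lem1}
1. As $s\to\infty$, the form $\ch(\bA)$ and its derivatives decay exponentially.

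2. For $s\le1$, it is a signed sum of contributions from the summands of $\cW$ and
$\cW'$. Use $ds/s$ in place of $ds$. As $s\to0$, a geometric summand has an asymptotic
expansion in powers $s^{l+1/2}$, $l\in\Z$. A finite summand contributes a polynomial in
$s^{-1/2}$, whose constant term is the Chern character of
$du\,\partial_u+d\theta\,\partial_\theta+u\nabla+(1-u)\nabla^*$.

3. On the faces $u=0$ and $u=1$, the part of $\ch(\bA)$ with degree $p$ on $B$ and
degree $e$ in $ds,d\theta$ vanishes if $p>q+e$.
\end{lemma}

\begin{proof}
1. For $s\ge2$, the form-degree zero part of $\bA^2$ is $s\Delta$, where
$\Delta=(c_0+c_0^*)^2$ is a Laplace-type operator plus a smoothing operator. Over
$\Lambda$, each fiber of the cone has a continuous contraction $h$. The operator
\[
h'=he^{-\Delta}+c_0^*\int_0^1e^{-t\Delta}\,dt
\]
is bounded on the Hilbert module completion, and $[c_0,h']=1$. Hence
\[
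\|y\|\le\|h'\|\left(\|c_0y\|+\|c_0^*y\|\right)\le2\|h'\|\,\|(c_0+c_0^*)y\|,
\]
so $\Delta$ is invertible over $\Lambda$. By the spectral invariance and decay results of
\cite[Section 6.1]{L}, the kernel of $e^{-s\Delta}$ decays exponentially in every
seminorm of $\fB$. This is uniform on compact parameter sets, by the semigroup property.

The Duhamel expansion of $e^{-\bA^2}$ is finite, as noncommutative degrees above $q$ can
be discarded. In each term, one of the heat operators has time at least a fixed
fraction of $s$. The other factors are heat operators, differential operators and
smoothing operators, with coefficients of polynomial growth in $s$. The claim follows.

2. Here $r=0$. Let $\delta_s$ multiply a form of total degree $l$ by $s^{-l/2}$, where we
count $du$, $ds/s$, $d\theta$ and the noncommutative degree. For a geometric summand, the
Chern character at $s$ is $\varphi\,\delta_s\TR_s\exp(-s\,\bA^2|_{s=1})$. The operator
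$\bA^2|_{s=1}$ is a generalized Laplacian with coefficients in an algebra of forms. Its
heat trace has an expansion in powers $s^{l-d/2}$, where $d$ is the odd fiber
dimension, by the usual parametrix construction \cite[Chapter 2]{BGV}. The supertrace has
even total degree, so $\delta_s$ contributes integer powers. For a finite summand the
claim is immediate from (\ref{A}).

3. Define the weight of an operator to be its form degree on $B$ plus the amount by
which it raises $N$. At $u=1$, the superconnection is the sum of the flat
superconnection $\sum_k s^{(1-k)/2}c_k$ of weight $1$, the operator $\sqrt s\,c_0^*$ of
weight $-1$, and terms of weight $0$. Each of the last carries a noncommutative degree,
a $ds$ or a $d\theta$. Thus $\bA^2$ has no part of weight $2$, and each of its terms of
weight $1$ carries one of these degrees. A product with nonzero supertrace preserves
$N$, so its weight is its degree on $B$. This degree is therefore at most $q+e$. At
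$u=0$, use the form degree minus the change in $N$.
\end{proof}

\begin{definition}
The torsion form $\cT(K)\in\Omega(B)$ is the constant term in the expansion, as
$\epsilon\to0$, of the fiber integral $\int_{[0,1]\times[\epsilon,\infty)}\ch(\bA)$.
When $K=f^*S'$, we write $\cT(M,M')$.
\end{definition}

The form is additive under direct sums and local on $B$. Over an open set where
all the data are constant products, it vanishes in positive degrees.

For a flat bundle $H$ with a metric, put $\psi_H=\nabla^*-\nabla$. For a complex $\cW$, let
$b_l(\cW)$ be the sum of the forms $\tr_s(\psi_H^{2l+1})$ over its finite summands.

\begin{proposition}\label{rigid}
Suppose that $p\ge q+3$.

1. If there are no finite summands, $\cT(K)^{[p]}$ is closed. If $\fB=\C$ and $p=2l$, then
$d\cT(K)^{[p]}=\kappa_l\,(b_l(\cW)-b_l(\cW'))$ for a constant $\kappa_l\ne0$.

2. Let all the data, including $a$, $a'$ and $K$, vary smoothly with $\theta\in[0,1]$,
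while the flat connections and metrics of the finite summands stay fixed. Then
$\cT(K)^{[p]}$ changes by an exact form.

3. The same holds if $K$ is multiplied by a nonzero scalar, or is replaced by a
comparison map $K'$ with $K'_0$ chain homotopic to $K_0$ on each fiber.
\end{proposition}

\begin{proof}
Apply Stokes' theorem to $\ch(\bA)$ on $[0,1]_u\times[\epsilon,\infty)$, or on its product
with $[0,1]_\theta$, and take constant terms in $\epsilon$. There is no contribution from
$s=\infty$. On the faces $u=0,1$ we need the part with degree $p+1$ on $B$ and $e=1$ in the
first case, and with degree $p$ and $e=2$ in the second. Both vanish by Lemma \ref{lem1}.

On the face $s=\epsilon$, only the finite summands have a constant term. It contains no
$d\theta$ under the assumptions of part 2. Its curvature is
$-du\,\psi_H-u(1-u)\psi_H^2$, which gives part 1 with
$\kappa_l=\pm\frac1{l!}\int_0^1(u(1-u))^l\,du$. Part 3 follows from part 2, using a path
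in $\C^*$ or the path $(1-\theta)K+\theta K'$.
\end{proof}

In particular, the class of $\cT(M,M')^{[p]}$ is independent of the metrics, the horizontal
distributions, $\partial$ and $\omega$.

\begin{proposition}\label{comp}
If $K:\cW_1\to\cW_2$ and $K':\cW_2\to\cW_3$ are comparison maps and $S$ belongs to
$\cW_2$, then in degrees $p\ge q+3$,
\[
\cT(K)+\cT(K')\equiv\cT(K'K)+\cT(S).
\]
\end{proposition}

\begin{proof}
For $0\le\theta\le\pi/2$, consider
\[
\begin{pmatrix}\cos\theta\;K&-\sin\theta\;S\\ \sin\theta\;K'K&\cos\theta\;K'\end{pmatrix}
:\cW_1\oplus\cW_2\longrightarrow\cW_2\oplus\cW_3.
\]
On each fiber this is homotopic to the composite of $K_0\oplus1$, a rotation and
$1\oplus K'_0$. So it is a comparison map, and Proposition \ref{rigid} applies.
\end{proof}

\subsection{Relation to Lott's Form}

In \cite[Section 7.2]{L}, a bundle $M$ is compared to $M'=Z\times B$ by a smoothing
cochain map $K$, with $K_0$ homotopic to $f^*$, and $\partial$ is self-adjoint. We normalize
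the cutoff as in the formula given there for the cochain part of the superconnection.
Lott's relative torsion form, paired with $\varphi$, is then up to sign the integral of
$\ch(\bB)$ over $u\in[0,1]$ and $t\in(0,\infty)$, where
\[
\bB=du\,\partial_u+dt\,\partial_t+\left(\tfrac12-u\right)N\frac{dt}t+\partial
+\sum_kt^{(1-k)/2}\left(uc_k+(1-u)c_k^*\right),\quad r=\rho(t).
\]

\begin{proposition}\label{same}
In degrees $p\ge q+3$, Lott's form is cohomologous to $\pm\cT(M,M')$.
\end{proposition}

\begin{proof}
Put $s=u(1-u)t$ and conjugate $\bB$ by $((1-u)/u)^{N/2}$. The result is (\ref{A}) with
$\omega=2\,du+(\frac12-u)\,ds/s$, except that $r=\rho(t)$. In view of Proposition
\ref{rigid}, it remains to change the cutoff. Put $r=(1-\theta)\rho(s)+\theta\rho(t)$,
which is smooth for $u\in[0,1]$ and $s>0$. The Stokes argument above applies on
$\{s\ge\epsilon\}$. The only new term is the integral over the face $s=\epsilon<1$ of
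the part of the Chern character containing $d\theta$. This part is supported where
$t\ge1$, so near $u=0$ and $u=1$, and each of its terms contains $K$ or $K^*$.

Near $u=0$, use the coordinates $w=1/t\in[0,1]$ and $\sigma=ut=s/(1-u)$. Conjugating
$\bB$ by $t^{N/2}$ gives
\[
d_{\sigma,w,\theta}+\sigma N\,dw+\partial+\sigma\sum_kw^kc_k+(1-\sigma w)\sum_kc_k^*.
\]
The coefficients are smooth up to $\sigma=0$. The heat operators of the uncoupled
Laplacians are strongly continuous on smooth sections down to time zero, and $K$ is
smoothing. Hence the Duhamel terms containing $K$ or $K^*$ have supertraces which are
continuous up to $\sigma=0$. There the superconnection is
$d_{w,\theta}+\partial+\sum_kc_k^*$, and the weight argument of Lemma \ref{lem1} shows
that these terms vanish in degrees $p>q+2$. The corner at $u=1$ is symmetric. So the new
term tends to zero with $\epsilon$.

The same continuity shows that the terms containing $K$ or $K^*$ are integrable. The other
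terms are integrable by the local index calculation of \cite[Section 6.3]{L}. Thus Lott's
integral is the limit of the integrals over $\{s\ge\epsilon\}$.
\end{proof}

\section{Fiber Bundles}\label{sec3}

\subsection{Cutting and Pasting}

Let $I$ and $I'$ be bundles over $B$ whose fibers are compact odd-dimensional manifolds with
boundary. Let $f:I\to I'$ be a smooth map over $B$ which identifies collars of the vertical
boundaries and maps the complement of the collar to the complement of the collar. Suppose
that on each fiber it is a homotopy equivalence, through maps and homotopies of this kind.

Let $M'$ and $L'$ be bundles with closed fibers, each containing $I'$ in codimension zero.
Give them flat $\fB$-vector bundles which are identified over $I'$. Form $M$ and $L$ by
replacing $I'$ with $I$. Extend $f$ by the identity to maps $M\to M'$ and $L\to L'$, and
pull back the flat bundles.

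\begin{proposition}\label{cut}
In degrees $p\ge q+3$,
\[
\cT(M,M')+\cT(L',L')\equiv\cT(M',M')+\cT(L,L').
\]
\end{proposition}

\begin{proof}
Choose the data to agree on all copies of the collar. Consider
\[
f\sqcup\Id:M\sqcup L'\longrightarrow M'\sqcup L'.
\]
The source and the target each contain two copies of the collar. Use these as necks, with
$\chi=1$ at the inner end, and twist both complexes as in (\ref{twist}), for
$0\le\theta\le\pi/2$. The map and its fiberwise homotopy inverse and homotopies are
stationary on the necks and preserve the inner pieces. Hence they are compatible with the
twist, and $(f\sqcup\Id)^*S'_\theta$ is a smooth family of comparison maps. At $\theta=0$
its torsion is the left side.

Multiplication by $e^{\theta\chi J}$ on the necks is unitary and carries (\ref{twist}) to
$d^M$. For $\theta=\pi/2$, it interchanges the two necks at their inner ends, up to a sign.
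We absorb the sign by multiplying by $-1$ on one inner piece, in both source and target. The
twisted complexes then become the untwisted complexes of the bundles with their inner pieces
interchanged. The map becomes $\Id\sqcup f:M'\sqcup L\to M'\sqcup L'$. Now apply
Proposition \ref{rigid}.
\end{proof}

\subsection{Bounding Families}

Take $\fB=\C$ and trivial coefficients. Let $W$ be a compact oriented manifold with boundary
$S^{4j}$, $j\ge1$. Let $M_W\to W$ be a bundle with closed odd-dimensional fiber $F$. Suppose
that its restriction $M$ to $S^{4j}$ has a fiber homotopy equivalence $f$ to
$M'=S^{4j}\times F$. Give the flat bundle $H$ of fiberwise cohomology a metric which is
parallel over $S^{4j}$.

\begin{proposition}\label{bound}
We have $\displaystyle\int_{S^{4j}}\cT(M,M')=\pm\kappa_{2j}\int_W\tr_s(\psi_H^{4j+1})$.
\end{proposition}

\begin{proof}
Let $\cW$ be the complex of $M_W$. Let $\iota$ and $P$ be the inclusion of, and the projection
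onto, the fiberwise harmonic forms. Let $h$ be $a_0^*$ times the Green's operator, and put
$\delta=a-a_0$. By the perturbation lemma \cite{Cr}, the finite sums
\[
\Phi=\sum_k(-h\delta)^k\iota,\qquad\Psi=\sum_kP(-\delta h)^k,\qquad a^H=P\delta\Phi
\]
define a flat superconnection $a^H$ on $H$ and cochain maps $\Phi:H\to\cW$ and
$\Psi:\cW\to H$. These maps are $\Omega(W)$-linear because $h\iota=Ph=h^2=0$. Also $a^H_0=0$,
and $a^H_1$ is the flat connection of $H$. Thus $\Phi$ is a comparison map. By Proposition
\ref{rigid}, $\int_{S^{4j}}\cT(\Phi)$ is the right side of the asserted formula.

Now restrict to $S^{4j}$. Give $M'$ constant data, put $K=f^*S'$, and let
$\Phi':(H',d)\to\cW'$ be the inclusion of the harmonic forms. The cochain map
$\Theta=\Psi K\Phi'$ has a parallel isomorphism as its leading term. Use this term to identify
$H'$ with $H$, including the metric. Put $\Theta_\theta=1+\theta(\Theta-1)$, which is invertible.
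The comparison maps
\[
\Phi\Theta_\theta:(H,\Theta_\theta^{-1}a^H\Theta_\theta)\longrightarrow\cW
\]
satisfy the assumptions of Proposition \ref{rigid}.2. So in degree $4j$,
\[
\cT(\Phi)\equiv\cT(\Phi\Psi K\Phi')\equiv\cT(K\Phi')\equiv\cT(K)+\cT(\Phi')-\cT(S').
\]
The last two terms come from constant data and vanish.
\end{proof}

\section{Arithmetic Groups and Homotopy Automorphisms}\label{sec4}

In this section all diagrams and mapping spaces are meant in the $\infty$-categorical sense.
Let $C$ be a topological category with finitely many objects, whose morphism spaces have the
homotopy types of finite complexes. Let $X$ be a $C$-diagram of spaces. Suppose that each
$X(c)$ has finite $\pi_0$ and $\pi_1$, and finitely generated higher homotopy groups which
vanish above some degree.

\begin{proposition}\label{split}
The groups $\pi_i\Aut(X)$ are finitely generated for $i\ge1$. Given $g\ge3$ and a homomorphism
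$\SL_g(\Z)\to\pi_0\Aut(X)$, form the homotopy pullback
\[
\cY=B\SL_g(\Z)\times_{B\pi_0\Aut(X)}B\Aut(X).
\]
Then $H^*(\SL_g(\Z);\Q)\to H^*(\cY;\Q)$ is injective.
\end{proposition}

\begin{proof}
\emph{Step 1: Simply connected values.} Let $C'$ be the Grothendieck construction of the
diagram $P_1X$ of fundamental groupoids. Up to equivalence it satisfies the assumptions on
$C$, since its morphism spaces are finite covers of those of $C$. Diagrams over $P_1X$ are the
same as $C'$-diagrams. Under this equivalence $X$ becomes the diagram $X'$ of universal covers.
Put $G=\Aut(X')$. There is a fiber sequence $G\to\Aut(X)\to\Aut(P_1X)$, and the last space has
finite $\pi_0$ and $\pi_1$ and no higher homotopy. Hence $\pi_0G\to\pi_0\Aut(X)$ has finite
kernel and its image has finite index. It is enough to prove the first assertion for $G$.

\emph{Step 2: The Postnikov tower.} Let $X_l$ be the $l$-th Postnikov stage of $X'$ and let
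$\pi_l$ be the diagram of $l$-th homotopy groups. Thus $X_1=*$, and $X_l=X'$ for large $l$. For
$l\ge2$, the diagram $X_l$ is the fiber of a $k$-invariant $k_l:X_{l-1}\to K(\pi_l,l+1)$
\cite{DK}. Put $G_l=\Aut(X_l)$. The $k$-invariant is natural and determines $X_l$, so there is
a fiber sequence
\begin{equation}\label{intseq}
G_l\longrightarrow G_{l-1}\times\Aut(\pi_l)\longrightarrow\Map(X_{l-1},K(\pi_l,l+1)),
\end{equation}
whose second map is the orbit map of $k_l$. The $i$-th homotopy group of the base is the
diagram cohomology group $H_l^{l+1-i}=H^{l+1-i}_{C'}(X_{l-1};\pi_l)$. The cobar resolution gives
a first quadrant spectral sequence converging to $H_l^*$, with $E_1$-terms
\[
\prod_{c_0,\dots,c_e}H^*\big(X_{l-1}(c_0)\times C'(c_0,c_1)\times\dots\times C'(c_{e-1},c_e);
\pi_l(c_e)\big).
\]
The products are finite and the spaces have finitely generated homology. So each group
$H_l^i$ is finitely generated, and replacing $\pi_l$ by $\pi_l\otimes R$, for a $\Q$-algebra $R$,
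replaces $H_l^i$ by $H_l^i\otimes R$. Induction using (\ref{intseq}) proves the first assertion.

\emph{Step 3: Extension of scalars.} Let $R$ be a finitely generated commutative $\Q$-algebra.
Let $A_l=C^*(X_l;\Q)\otimes R$ be the contravariant diagram of commutative differential graded
$R$-algebras given by Sullivan's cochains. Let $G_l(R)$ be the opposite of its automorphism
group. Put $V=\operatorname{Hom}(\pi_l,R)$. The $k$-invariant gives a map of diagrams of
complexes $k:V[-l-1]\to A_{l-1}$. By the Eilenberg--Moore theorem, $A_l$ is the algebra obtained
from $A_{l-1}$ by making $k$ nullhomotopic. We claim that there is a fiber sequence, natural in $R$,
\begin{equation}\label{ratseq}
G_l(R)\longrightarrow G_{l-1}(R)\times\Aut(\pi_l\otimes R)\longrightarrow\Map(V[-l-1],A_{l-1}).
\end{equation}

An endomorphism of $A_l$ is a map $A_{l-1}\to A_l$ together with a nullhomotopy of its composite
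with $k$. Each value of $A_{l-1}$ has a minimal model with generators in degrees at most $l-1$.
The map $A_{l-1}\to A_l$ is bijective on cohomology in these degrees and injective in degree
$l$. Induction over the generators, followed by passage to the limit over $C'$, gives
$\Map(A_{l-1},A_{l-1})\simeq\Map(A_{l-1},A_l)$. For $f\in\End(A_{l-1})$, the required nullhomotopies
are the lifts of $fk$ to the fiber $F$ of $A_{l-1}\to A_l$. The lowest cohomology of $F$ is $V$, in
degree $l+1$, so $\Map(V[-l-1],F)$ is the discrete set $\End(V)$. Thus the natural map of monoids
from the endomorphisms of the triple $(A_{l-1},V,k)$ to $\End(A_l)$ is an equivalence. This
proves (\ref{ratseq}).

The homotopy groups of the base of (\ref{ratseq}) are $H_l^{l+1-i}\otimes R$. For $R=\Q$, taking
cochains maps (\ref{intseq}) to (\ref{ratseq}). By induction and the five lemma,
\begin{equation}\label{ratiso}
\pi_iG_l\otimes\Q\cong\pi_iG_l(\Q)\qquad(i\ge1).
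\end{equation}

\emph{Step 4: Algebraicity.} We claim that $R\mapsto\pi_0G_l(R)$ is a linear algebraic group over
$\Q$, and that for $i\ge1$, $R\mapsto\pi_iG_l(R)$ is a finite-dimensional vector group.

We use induction and the exact sequence of (\ref{ratseq}). In characteristic zero, natural
homomorphisms between vector groups are linear, so their kernels and cokernels are vector
groups. Thus for $i\ge1$, the functor $\pi_iG_l$ is a commutative extension of one vector group by
another. The functor $\Aut(\pi_l\otimes R)$ is the unit group of the finite-dimensional algebra
$\End(\pi_l)\otimes\Q$. The functor $\pi_0G_l$ is an extension, by a vector group, of the closed
subgroup of $\pi_0G_{l-1}(-)\times\Aut(\pi_l\otimes-)$ which fixes $k_l\in H_l^{l+1}\otimes\Q$.

All these extensions are exact on $R$-points for every $R$. Lifting the universal point of the
quotient shows that the middle functor is represented by the product of the outer two schemes.
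A commutative unipotent group in characteristic zero is a vector group. This proves the claim.

Take $l$ large, and write $G(R)=G_l(R)$ and $\cG=\pi_0G(-)$. The action of $\cG$ on $\pi_iG(-)$ is
natural and additive, and so is an algebraic representation.

\emph{Step 5: A section.} Let $\sigma:\SL_g\to\cG$ be a homomorphism of algebraic groups. Regard
$R\mapsto B\SL_g(R)$ and $R\mapsto BG(R)$ as diagrams of spaces indexed by the algebras $R$. The
second has a finite Postnikov tower, with first stage $B\cG$. The obstructions to lifting $B\sigma$
through this tower lie in the cohomology of the diagram $B\SL_g$, in positive degrees, with
coefficients in the representations $\pi_iG(-)$. This diagram is the realization of the
representable functors $\SL_g^{\times e}$, $e\ge0$. By Yoneda's lemma, its cohomology is computed by
the Hochschild complex of regular cochains. That complex has no cohomology in positive degrees,
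since $\SL_g$ is linearly reductive. So $B\sigma$ lifts. Evaluating at $\Q$ gives a lift
\begin{equation}\label{lift}
B\SL_g(\Q)\longrightarrow BG(\Q).
\end{equation}

Let $\Pi_1$ be the fiber product of $\SL_g(\Z)$ and $\pi_0G$ over $\pi_0\Aut(X)$. By Step 1, the map
$\Pi_1\to\SL_g(\Z)$ has finite kernel and an image of finite index. The image of $\Pi_1$ in
$\SL_g(\Z)\times\cG(\Q)$ is a finitely generated linear group. By Selberg's lemma it has a
torsion-free subgroup of finite index. This subgroup is the graph of a homomorphism
$\Pi\to\cG(\Q)$, with $\Pi$ of finite index in $\SL_g(\Z)$.

For $g\ge3$, every finite-dimensional representation of $\Pi$ over $\Q$ agrees, on a subgroup of finite
index, with an algebraic representation of $\SL_g$ \cite[Section 16]{BMS}. After shrinking $\Pi$, and by
Zariski density, our homomorphism is therefore the restriction of some $\sigma:\SL_g\to\cG$. Let
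$\Pi_2\subset\Pi_1$ be the preimage of its graph. Consider
\[
\cY_2=B\Pi_2\times_{B\pi_0G}BG\longrightarrow\cY_\Q=B\Pi\times_{B\cG(\Q)}BG(\Q).
\]
On fundamental groups this map is onto with finite kernel. On universal covers it is a rational
equivalence, by (\ref{ratiso}). So it is an isomorphism on rational cohomology. By (\ref{lift}),
$\cY_\Q\to B\Pi$ has a section. By transfer, the rational cohomology of $\SL_g(\Z)$ injects into that of
$\Pi$, and hence into that of $\cY_2$. Finally, $\cY_2\to B\SL_g(\Z)$ factors through $\cY$.
\end{proof}

\section{Self-Embeddings and Disc Bundles}\label{sec5}

\subsection{Borel Classes of Self-Embeddings}

Put $U_g=\#^g(S^2\times S^3)$. We model the complement $U_{g,1}$ of an open disc by
$[0,g]\times[0,1]^4$, with a copy of $S^2\times S^3$ summed into each unit cube. Let $\partial_1$ be the
face where the last coordinate is $1$, and $\partial_0$ the union of the other faces. Let $\cP_g$ be the
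monoid of self-embeddings of $U_{g,1}$ which are the identity near $\partial_0$ and are isotopic, through
such embeddings, to elements of $\Diff_\partial(U_{g,1})$. The action on $H_2$ gives a map
$B\cP_g\to B\GL_g(\Z)$. We use three known results.

\smallskip
\emph{(a) The Weiss fiber sequence} \cite[Section 4]{Ku}. There is a fiber sequence
\begin{equation}\label{weiss}
B\Diff_\partial(U_{g,1})\longrightarrow B\cP_g\longrightarrow B(B\Diff_\partial(D^5))
\end{equation}
with simply connected base. Its extension to the left is the map
$B\Diff_\partial(D^5)\to B\Diff_\partial(U_{g,1})$ given by extending by the identity.

\smallskip
\emph{(b) Convergence of embedding calculus.} Let $C_k$ be the topological category whose objects are
the disjoint unions of an open collar of $\partial_0$ with at most $k$ copies of $\R^5$. Its morphisms
are the embeddings which fix the boundary. Let $X=\Emb_{\partial_0}(-,U_{g,1})$, a presheaf on each
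$C_k$. The $k$-th Taylor approximation to $\Emb_{\partial_0}(U_{g,1},U_{g,1})$ is the derived mapping
space $\Map_{C_k}(X,X)$ \cite[Section 9]{BW}.

Krannich and Kupers \cite{KK1}, improving on \cite{GW,GK}, showed that the Taylor tower converges for a
compact triad of dimension at least five when the inclusion of the free boundary $\partial_1$ is an
equivalence on tangential $2$-types. This condition holds when the manifold is spin and both it and
$\partial_1$ are connected and simply connected. Thus the map of monoids
\begin{equation}\label{conv}
\Emb_{\partial_0}(U_{g,1},U_{g,1})\longrightarrow\holim_k\Map_{C_k}(X,X)
\end{equation}
is a weak equivalence.

\smallskip
\emph{(c) Borel's theorem} \cite{Bo}, \cite[Section I(g)]{BL}. For a flat bundle $F$, the form
$\tr(\psi_F^{4j+1})$ is closed and represents a characteristic class
$\beta_j\in H^{4j+1}(B\GL(\Z);\R)$, additive under direct sums. For $j\ge1$, this class is nonzero on
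$\SL_g(\Z)$ when $g$ is large.

\begin{lemma}\label{mcg}
There is a homomorphism $\SL_g(\Z)\to\pi_0\cP_g$ which lifts the standard action on $H_2(U_{g,1})$.
\end{lemma}

\begin{proof}
Let $V=\natural^g(S^2\times D^4)$, and let $D\subset\partial V$ be a disc with complement $U_{g,1}$.
Handle slides realize the elementary matrices, so the image of $\pi_0\Diff_D(V)\to\GL_g(\Z)$ contains
$\SL_g(\Z)$. We claim that this map is injective.

Suppose that a diffeomorphism acts trivially on $H_2(V)=\pi_2(V)$. The cores of the $2$-handles, with
their boundaries on $D$, are then homotopic to their images. They are isotopic to their images by general
position, as $\dim V=6$. The normal framings agree, as $\pi_2(SO(4))=0$. So after an isotopy the
diffeomorphism is supported in a collar of $U_{g,1}$. It is then a pseudoisotopy of a simply connected
$5$-manifold, and is isotopic to the identity by Cerf's theorem \cite{Ce}. This proves the claim, and
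restriction to $U_{g,1}$ gives the homomorphism.
\end{proof}

\begin{proposition}\label{borel}
For $j\ge1$ and $g$ large, $\beta_j$ is nonzero in $H^{4j+1}(B\cP_g;\R)$.
\end{proposition}

\begin{proof}
Let $X_{(k)}$ be the $k$-th Postnikov stage of $X|_{C_k}$. The values of $X$ and the morphism spaces of
$C_k$ are, up to homotopy, finite unions of products of framed configuration spaces of simply connected
$5$-manifolds. They are finite complexes with finite fundamental groups. So Proposition \ref{split}
applies to $X_{(k)}$. Put $G_{(k)}=\Aut(X_{(k)})$. By (\ref{conv}), $\cP_g$ is equivalent to a union of
components of $\holim_kG_{(k)}$, and this limit has countable homotopy groups, including $\pi_0$.

Fix $i\ge1$. The groups $\pi_iG_{(k)}$ are countable, and by the Milnor sequence so is
$\lim^1_k\pi_iG_{(k)}$. A tower of countable abelian groups with countable $\lim^1$ satisfies the
Mittag-Leffler condition \cite{Gr}. It follows that $\pi_i\cP_g=\lim_k\pi_iG_{(k)}$. The stable images
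form a tower of surjections with countable limit, and such a tower is eventually constant. Thus
$\pi_i\cP_g\to\{\pi_iG_{(k)}\}$ is an isomorphism of pro-groups.

Using Lemma \ref{mcg}, pull back $B\cP_g$ and $BG_{(k)}$ to spaces $\cY_\infty$ and $\cY_{(k)}$ with
fundamental group $\SL_g(\Z)$. Then $\cY_\infty\to\{\cY_{(k)}\}$ is an isomorphism on all homotopy
pro-groups. By \cite[Theorem 4.3]{AM},
\[
H^*(\cY_\infty;\Q)=\varinjlim_kH^*(\cY_{(k)};\Q).
\]
By Proposition \ref{split}, $H^*(\SL_g(\Z);\Q)$ injects into each term, and hence into the colimit. So
$\beta_j$ is nonzero on $\cY_\infty$, which maps to $B\cP_g$.
\end{proof}

\subsection{The Disc Bundles}

Let $E\to S^{4j}$ be a $D^5$-bundle which is trivialized near its vertical boundary. Let $U_E\to S^{4j}$
be obtained from $S^{4j}\times U_g$ by replacing a fixed disc with $E$. Since $D^5$ is convex, a partition
of unity gives a fiberwise map $f:E\to S^{4j}\times D^5$ which is the identity near the boundary. On each
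fiber it is a homotopy equivalence of the kind required in Proposition \ref{cut}.

\begin{proposition}\label{discs}
For each $j\ge1$ there are $g$, a disc bundle $E\to S^{4j}$, and a compact oriented manifold $W$ with
boundary $S^{4j}$, such that $U_E$ extends to a smooth bundle of oriented manifolds over $W$, and
\[
\int_W\tr(\psi_F^{4j+1})\ne0.
\]
Here $F$ is the flat bundle of second homology groups, with a metric which is parallel over $S^{4j}$.
\end{proposition}

\begin{proof}
Juxtaposition in the first coordinate makes $\coprod_gB\cP_g$ a topological monoid. It is homotopy
commutative, since two blocks can be shrunk and moved around each other using the first two coordinates.
Let $\mathcal H$ be the identity component of its group completion, and let $B\cP_\infty$ be the homotopy
colimit of the $B\cP_g$. By the group completion theorem, in the form given in \cite{R}, the map
$B\cP_\infty\to\mathcal H$ has an acyclic homotopy fiber $A$.

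The class $\beta_j$ gives a primitive class on the $H$-space $\mathcal H$, which is nonzero by Proposition
\ref{borel}. It vanishes on Pontryagin products of classes of positive degree. By the Milnor--Moore theorem,
spherical classes generate $H_*(\mathcal H;\R)$ as an algebra. So $\beta_j$ is nonzero on some element of
$\pi_{4j+1}(\mathcal H)$.

Lift this element to a map of pairs $(D^{4j+1},S^{4j})\to(B\cP_\infty,A)$. As $A$ is acyclic, it has the
oriented bordism groups of a point. So $S^{4j}\to A$ extends over a compact connected oriented manifold $W$.
The resulting map $W\cup D^{4j+1}\to B\cP_\infty$ pairs nontrivially with $\beta_j$, since its image in
$\mathcal H$ is homologous to the chosen spherical class.

We now lift through (\ref{weiss}). Take $A$ to be a CW complex. Choose finite connected subcomplexes
$A_0\subset A_1\subset\dots\subset A_{2d}$ of $A$, with $d=4j+1$, such that $A_0$ contains the image of $W$
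and each inclusion is zero on reduced integral homology. Each inclusion $A_l\subset A_{l+2}$ is then zero on
reduced cohomology with any constant coefficients. Consequently, any map from $A_{2d}$ to a simply connected
space lifts, on $A_0$, to the $(d+1)$-connected cover of that space. It is therefore nullhomotopic on $W$.

By compactness, the map from $A_{2d}\cup D^{4j+1}$ lands in some $B\cP_g$. It follows that the composite
$W\to B\cP_g\to B(B\Diff_\partial(D^5))$ is nullhomotopic. So $W$ lifts to $B\Diff_\partial(U_{g,1})$. On
$\partial W$, the nullhomotopy in $B\cP_g$ provided by $D^{4j+1}$ deforms this lift into the fiber
$B\Diff_\partial(D^5)$. This defines $E$. Capping off the fibers gives the extension of $U_E$. The parallel
metric extends over $D^{4j+1}$, so the integral is the value of $\beta_j$ on $W\cup D^{4j+1}$.
\end{proof}

\begin{corollary}\label{nonzero}
For this $E$, for $\fB=\C$, and for every even $m\ge0$,
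\[
t_{j,m}=\int_{S^{4j}}\cT(S^m\times U_E,\;S^m\times S^{4j}\times U_g)\ne0.
\]
\end{corollary}

\begin{proof}
Over $W$, the flat bundles $H^0$ and $H^5$ of the $U_g$-bundle are trivial, while $H^2\cong F^*$ and
$H^3\cong F$ by Poincar\'e duality. With the dual metric, $\psi_{F^*}$ is minus the transpose of $\psi_F$.
Hence $\tr(\psi_{F^*}^{4j+1})=-\tr(\psi_F^{4j+1})$. The factor $S^m$ doubles the supertrace. So for the fiber
$S^m\times U_g$ we have $\tr_s(\psi_H^{4j+1})=-4\tr(\psi_F^{4j+1})$. Now use Propositions \ref{bound} and
\ref{discs}.
\end{proof}

\begin{remark}
Applying the transgression formula of \cite{BL} over $W$ shows in the same way that the Bismut--Lott torsion
class of $U_E$ is nonzero. By \cite[Theorem 0.1]{PZZ} and additivity \cite{I}, the Igusa--Klein torsion of $E$
is nonzero. This is the invariant which detects $K_{4j+1}(\Z)\otimes\Q$ in the stable range. We do not use this
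remark.
\end{remark}

\section{Diffeomorphism Groups}\label{sec6}

Let $Z$ be a closed connected manifold of odd dimension $n$, with fundamental group $\Gamma$ and classifying map
$\nu:Z\to B\Gamma$. The flat bundle $\cD=\fB\times_\Gamma\widetilde Z$ has a parallel Hermitian metric. It also
has a partially flat connection $\nabla^\cD$ such that, for $\varphi=Z_\tau$,
\begin{equation}\label{chern}
[\varphi\ch(\nabla^\cD)]=c_{\deg\tau}\;\nu^*[\tau]\quad\text{in }H^*(Z;\C),
\end{equation}
with $c_{\deg\tau}\ne0$ \cite[Proposition 3]{L}.

For $\alpha\in\pi_i^0(Z)$, $i\ge2$, let $M\to S^{i+1}$ be the associated bundle. Choose a fiber homotopy
equivalence $f:M\to M'=S^{i+1}\times Z$ which is the identity over the base point. Use the coefficients $\cD$
on $M'$ and $f^*\cD$ on $M$. For $\tau$ extendable of degree at most $i-2$, put
\[
\langle\tau,\cT(\alpha)\rangle=\int_{S^{i+1}}\cT(M,M').
\]
Any two choices of $f$ are homotopic on each fiber, compatibly with the coefficients, since they agree over the
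base point. So by Proposition \ref{rigid}, this number depends only on $\alpha$ and $\tau$. It is additive in
$\alpha$, since two elements can be represented by data which are constant products outside of disjoint discs.
For aspherical $Z$ it is Lott's invariant up to sign, by Proposition \ref{same}.

\subsection{Framed Cycles}

Assume the hypotheses of Theorem \ref{thm2}, and put $m=n-5$.

\begin{lemma}\label{cycle}
There are a closed oriented $q$-manifold $Y\subset S^{q+4j}$ with trivial normal bundle, a map $\lambda:Y\to Z$
and a splitting $\lambda^*TZ\cong\xi\oplus\R^5$, such that $\lambda_*[Y]=kx$ for some integer $k\ne0$.
\end{lemma}

\begin{proof}
Passing to the orientation cover, we may assume that $Z$ is oriented. Let $V_5\to Z$ be the bundle of orthonormal
$5$-frames, taken to be positively oriented if $n=5$. Its fiber is $SO(n)/SO(m)$. The rational cohomology of the
fiber is generated by the Euler class of the complementary bundle, if $m>0$, and by odd classes which transgress
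to the Pontryagin classes $p_l(TZ)$ with $l>m/2$. These have degree at least $2n-6$. They vanish if $n\ge7$, for
reasons of dimension, and also if $n=5$ and $p_1(TZ)=0$. In these cases $V_5\to Z$ is onto on rational homology,
by the Leray--Hirsch theorem. If $n=5$, it is in any case onto in degrees at most $3$. So $x$ lifts to
$H_q(V_5;\Q)$.

The suspension $\Sigma^{4j}(V_5)_+$ is rationally a wedge of spheres. So a nonzero multiple of the lift is carried
by a map $S^{q+4j}\to\Sigma^{4j}(V_5)_+$. The Pontryagin--Thom construction gives $Y$ and a map $Y\to V_5$.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $Y$, $\lambda$ and $\xi$ from Lemma \ref{cycle}, and $E$ and $g$ from Proposition \ref{discs}. Let
$\Sigma\to Y$ be the unit sphere bundle of $\xi\oplus\R$, with fiber $S^m$. Its fiberwise normal bundle in
$\xi\oplus\R^5$ is trivial. The exponential map therefore gives an embedding $\Sigma\times D^5\to Y\times Z$ over
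$Y$, whose image over $y$ lies in a small ball around $\lambda(y)$. On this image, radial parallel transport
identifies $\cD$ with the pullback of $\lambda^*\cD$ from $Y$.

Over $B=Y\times S^{4j}$, put
\begin{align*}
I'&=\Sigma\times S^{4j}\times D^5,&M'&=B\times Z,&L'&=\Sigma\times S^{4j}\times U_g,\\
I&=\Sigma\times E,&&&L&=\Sigma\times U_E.
\end{align*}
Let $M$ be obtained from $M'$ by replacing $I'$ with $I$. Give $L$ and $L'$ the coefficients pulled back from
$\lambda^*\cD$.

We may assume that $E$ is a product, and that $f$ is the identity, outside of a compact subset of the interior of
a disc $D^{4j}\subset S^{4j}$. Identify $Y\times D^{4j}$ with a tubular neighborhood of $Y$ in $S^{i+1}$. The
restriction of $M$ to $Y\times D^{4j}$ extends, as a product, to a bundle over $S^{i+1}$. This bundle is fiber
homotopy trivial by $f$, and so defines $\alpha\in\pi_i^0(Z)$.

Let $\tau$ be extendable, with $q\le\deg\tau\le i-2$. Choose the geometric data to be constant products outside of
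$Y\times D^{4j}$. By locality of the torsion form,
\[
\langle\tau,\cT(\alpha)\rangle=\int_B\cT(M,M').
\]
The form $\cT(M',M')$ can be computed from constant data, and $\cT(L',L')$ from data pulled back from $Y$. So both
have integral zero over $B$. Proposition \ref{cut} now gives
\[
\langle\tau,\cT(\alpha)\rangle=\int_B\cT(L,L').
\]

On $L$ and $L'$, use the metric and the connection pulled back from $\lambda^*\cD$. As this metric is parallel, the
superconnection (\ref{A}) is the tensor product of $\lambda^*\nabla^\cD$ with the corresponding superconnection for
trivial complex coefficients. Let $\cT_\C(L,L')$ be the torsion form of the latter. Then
\[
\cT(L,L')=\pm\,\lambda^*\big(\varphi\ch(\nabla^\cD)\big)\wedge\cT_\C(L,L').
\]
Since $\dim Y=q$, only the components of $\cT_\C(L,L')$ of degree at least $4j$ contribute to the integral. These
are closed, by Proposition \ref{rigid}. So by (\ref{chern}), we may replace the first factor by
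$c_{\deg\tau}\,\lambda^*\nu^*[\tau]$. If $\deg\tau>q$, this class is zero. If $\deg\tau=q$, the remaining integral is
over a slice $\{y\}\times S^{4j}$, where $L$ restricts to $S^m\times U_E$. We obtain
\[
\langle\tau,\cT(\alpha)\rangle=\pm\,c_q\,t_{j,m}\,k\,\langle\tau,x\rangle.
\]
The coefficient is nonzero by Corollary \ref{nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that (\ref{Tmap}) is not onto. Then there are linear combinations $\tau_{q'}$ of the chosen cocycles, of
degrees $q'=i+1-4j'$ with $j'\ge1$, which are not all zero and which satisfy
$\sum_{q'}\langle\tau_{q'},\cT(\alpha)\rangle=0$ for all $\alpha$. Let $q$ be the least degree with $\tau_q\ne0$. As
the chosen cocycles represent a basis and $Z$ is aspherical, there is an $x\in H_q(Z;\Q)$ with
$\langle\tau_q,x\rangle\ne0$. For the element $\alpha$ given by Theorem \ref{thm2}, the sum is
$c\,\langle\tau_q,x\rangle\ne0$. This is a contradiction.
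\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Embed $S^{n-5}\times D^5$ in the interior of $D^n$ in the standard way. Over $S^{4j}$, replace it with
$S^{n-5}\times E$. This defines an element of $\pi_{4j-1}(\Diff_\partial(D^n))$. For any embedding $D^n\subset Z$, its
image $\alpha\in\pi^0_{4j-1}(Z)$ is the element constructed in the proof of Theorem \ref{thm2} when $Y$ is a point.
With trivial complex coefficients, that proof shows that the torsion invariant of $\alpha$ is
$\pm t_{j,n-5}\ne0$. Since the invariant is a homomorphism to $\C$, the element $\alpha$ has infinite order.
\end{proof}

\end{document}
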